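\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\fraka}{\mathfrak{a}}
\newcommand{\frakm}{\mathfrak{m}}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{proposition}[subsubsection]{Proposition}
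\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}

\title{Dimension counting over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a local-global principle for polynomials over a fixed finite field. Given any constructible condition on the Taylor expansions of a system of forms at several varying points, if the closed point sieve predicts that the condition holds with positive probability, then there are forms of arbitrarily large degree that satisfy it. We deduce that existence proofs by dimension counting carry over to finite fields, up to an obstruction at finitely many points, provided the count is also carried out along graphs of Frobenius. This answers a question of Poonen at the level of existence. A key ingredient is a method for changing a polynomial at finitely many points without creating new coincidences elsewhere. We give applications to multisecant and multitangent lines.
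\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We first describe the question that this paper addresses and what was known about it. The theorems themselves are stated in section \ref{subsec.results}.

\subsection{Motivation}

\subsubsection{Dimension counting}
Why does a general plane curve have no line tangent to it at three points? A line with three marked points depends on five parameters, and tangency at the marked points imposes six conditions on a curve of large degree. The curves with a tritangent therefore lie in a proper subvariety of the space of all curves. Over an infinite field, some curve lies outside of it.

The same argument proves Bertini's theorem, the Whitney embedding theorem, and many other statements of general position. Over a finite field $\bbF_q$ its last step fails, because a proper subvariety can contain every rational point.

\subsubsection{The closed point sieve}
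For Bertini's theorem, Poonen \cite{poonen:bertini} found a substitute.

\begin{theorem*}[Poonen]
Let $V\subset\bbP^n_{\bbF_q}$ be smooth and quasi-projective of pure dimension. As $d\to\infty$, the proportion of hypersurfaces of degree $d$ that are transverse to $V$ tends to $\zeta_V(\dim V+1)^{-1}$. In particular, such hypersurfaces exist.
\end{theorem*}

The limit is the probability one obtains by pretending that the Taylor expansions at different closed points are independent. Poonen's method, the closed point sieve, has been extended to complete intersections \cite{bucur-kedlaya}, semiample systems \cite{erman-wood}, hypersurfaces containing a subscheme \cite{gunther}, singular varieties \cite{ghosh-krishna, ajit-bertucci}, and more general first-order conditions \cite{bertucci}. Nguyen \cite{nguyen} used it for embeddings and Lefschetz pencils, where the conditions involve pairs of points.

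\subsubsection{Poonen's principle}
At the end of his survey \cite{poonen:sieve}, Poonen observes that existence results about polynomials that are proved by dimension counting over infinite fields seem always to have finite field counterparts accessible to the sieve. He asks whether this principle can be made precise and proved.

A general answer must treat arbitrary conditions at several points, and here the sieve meets a difficulty. Its estimate for points of large degree works by adding $p$th powers to a polynomial, so that the value and the derivatives can be chosen one after another. This device does not separate the values at two different points. Consider, for instance, the three equations
\[ f(x)=y,\qquad f(y)=x+1,\qquad f(xy)=x+y \]
in two unknowns. If $f\in\bbF_q[t]$ has degree $d$, then a solution of the first two may have degree about $d^2$ over $\bbF_q$. Such a solution determines $f$, and no randomness is left with which to avoid the third equation.

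\subsection{Results}\label{subsec.results}

\subsubsection{Conditions at several points}
Let $\Omega=\overline{\bbF}_q$, let $p$ be its characteristic, and let $F$ be the map that raises all coordinates to the $q$th power. Fix $n,c\geq 1$ and $r\geq 0$. Let $S_d$ be the space of forms of degree $d$ in $\bbF_q[x_0,\ldots,x_n]$.

For $f\in S_d^c$ and $x\in\bbP^n(\Omega)$, let $x_j$ be the first coordinate that does not vanish at $x$. As in \cite{poonen:bertini}, the \emph{jet} $j^rf(x)$ is the vector of Taylor coefficients at $x$, of order at most $r$, of $f/x_j^d$ in the variables $x_i/x_j$. The pair $(x,j^rf(x))$ is a point of
\[ J:=\bbP^n\times\bbA^{N_0},\qquad N_0=c\tbinom{n+r}{n}. \]

\begin{definition}
A \emph{condition} is a finite collection $\calZ$ of constructible sets $Z\subset J^k$ defined over $\Omega$, where $k\geq1$ may depend on $Z$. A tuple $(x_1,\ldots,x_k)$ of geometric points is \emph{bad} for $f$ if $(x_i,j^rf(x_i))_i$ lies in a member of $\calZ$. We say that $f$ \emph{avoids} $\calZ$ if it has no bad tuple.
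\end{definition}

Conditions on the restriction of $f$ to a subvariety of $\bbP^n$ are a special case. So is the prescription of jets at finitely many points.

\subsubsection{A local-global principle}
Choose at each closed point of $\bbP^n$ a uniformly random jet with entries in the residue field, independently for different points. Let $\mu(\calZ)$ be the probability that this family of jets has no bad tuple. This is the density predicted by the sieve: by \cite[Lemma 2.1]{poonen:bertini},
\[ \mu(\calZ)=\lim_{e\to\infty}\lim_{d\to\infty}\frac{\#\{f\in S_d^c\text{ with no bad tuple of points of degree}\leq e\}}{\#S_d^c}. \]
For conditions at one point it is an Euler product.

\begin{maintheorem}\label{thm.local-global}
Let $\calZ$ be any condition with $\mu(\calZ)>0$. Then, for infinitely many $d$, there is an $f\in S_d^c$ that avoids $\calZ$.
\end{maintheorem}

\begin{remark}
Constructibility is needed. Bertucci \cite[section 3]{bertucci} gives a set-theoretic condition with positive Euler product that no form satisfies.
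\end{remark}

\subsubsection{The dimension count}
The classical count for $Z\subset J^k$ asks that $Z$ have codimension greater than $kn$. Over $\bbF_q$, points of small degree can still cause trouble: a curve with more rational points than $\bbP^3$ does not embed in $\bbP^3$. There is also a second obstruction.

\begin{example}
Let $n=c=1$, and call $(x_1,x_2)$ bad if $x_2=Fx_1$ and $f(x_1)=f(x_2)=0$. This has codimension $3>2$, but no non-constant form over $\bbF_q$ avoids it.
\end{example}

\begin{definition}\label{def.overdetermined}
A constructible set $Z\subset J^k$ is \emph{overdetermined} if, for every surjection $\tau:\{1,\ldots,k\}\to\{1,\ldots,s\}$ and all integers $a_i\geq0$, the pre-image of $Z$ under
\[ J^s\to J^k,\qquad (\omega_1,\ldots,\omega_s)\mapsto (F^{a_i}\omega_{\tau(i)})_i \]
has codimension greater than $sn$.
\end{definition}

Our version of Poonen's principle says that there is no third obstruction.

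\begin{maintheorem}\label{thm.count}
Let $\calZ$ be a condition in which each $Z\subset J^k$ has codimension greater than $kn$. Let $e$ be sufficiently large, and prescribe arbitrary jets at the closed points of degree at most $e$. Then, for infinitely many $d$, there is an $f\in S_d^c$ with these jets such that every bad tuple contains either
\begin{enumerate}
\item a point of degree at most $e$, or
\item two entries with $x_j=F^ax_i$, where $i\neq j$ and $0\leq a\leq e$.
\end{enumerate}
If the members of $\calZ$ are overdetermined, then $f$ can be chosen so that every bad tuple satisfies (1).
\end{maintheorem}

For questions about the zero locus of $f$, we can prescribe non-zero values at all the small points. This gives a Bertini theorem with no local hypothesis.

\begin{maincorollary}\label{cor.bertini}
Suppose that the members of $\calZ$ are overdetermined and consist of tuples of jets with zero constant terms. Then, for infinitely many $d$, there is an $f\in S_d^c$ that avoids $\calZ$.
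\end{maincorollary}

\begin{remark}
These are existence theorems. The sieve supplies the hypothesis of Theorem \ref{thm.local-global}, but the forms are built by a different method, and their degrees form a sparse set. In the special cases cited above, the sieve also gives a density, which we do not obtain.
\end{remark}

\subsubsection{Applications}
In section \ref{sect.applications} we work out two examples. Over every finite field, and in arbitrarily large degree, we obtain:
\begin{enumerate}
\item smooth complete intersections of codimension $c\geq2$ in $\bbP^n$ that meet every geometric line in at most $(2n-2)/(c-1)$ points;
\item smooth plane curves with no tritangent, no hyperflex, and no flex whose tangent line is tangent elsewhere.
\end{enumerate}

\subsection{Questions}
Two problems remain open.
\begin{enumerate}
\item Does Theorem \ref{thm.local-global} hold for all large $d$? Is $\mu(\calZ)$ the density of the forms that avoid $\calZ$?
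\item Is there an algorithm that decides whether $\mu(\calZ)>0$?
\end{enumerate}

\subsection{Outline}
In section \ref{sect.tuples} we fix notation and introduce the Schanuel property, which says that a map satisfies no unexpected equations at points of large degree.

In section \ref{sect.random} we show that a random Galois-equivariant map has this property, and that it does solve the equations it is expected to solve. This pair of statements follows the pattern of the model theory of generic curves and functions in characteristic zero \cite{chkp, koiran, zilber}, and our bookkeeping uses predimensions in the sense of Hrushovski \cite{hrushovski:sm}.

In section \ref{sect.rigid} we construct polynomials for which unexpected solutions are isolated. Here we use Poonen's device of adding $p$th powers \cite[Lemma 2.6]{poonen:bertini}.

Section \ref{sect.approximation} deals with the isolated solutions. We replace the values of such a polynomial by random ones at finitely many points, and then realize the resulting function by a rational expression in $x$ and $x^Q$ that does not depend on $Q$. For suitable $Q$, no new solutions appear. We use ultraproducts of Frobenius maps, as in \cite{hrushovski:frob}, but need only \L o\'s's theorem and the compactness theorem from logic.

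In section \ref{sect.proofs} we prove the main theorems, and in section \ref{sect.applications} we give the applications.

\section{Tuples of points}\label{sect.tuples}

Varieties and constructible sets are defined over $\Omega$ unless we say otherwise, so there are only countably many of them in a given space. The letter $K$ denotes an algebraically closed extension of $\Omega$. For a tuple $w$ from $K$, we write $\td(w)$ for the transcendence degree of $\Omega(w)/\Omega$, and $\td(w/\beta)=\td(\beta,w)-\td(\beta)$. The \emph{locus} of $w$ is the smallest closed subvariety containing it.

Until section \ref{sect.proofs}, we work with values of maps on affine space. Put $m=n+1$, and for $N\geq1$ put
\[ Y_N=\bbA^m\times\bbA^N. \]
The \emph{base point} of $(x,y)\in Y_N$ is $x$. For $w\in Y_N^k$ and $I\subset[k]=\{1,\ldots,k\}$, we write $w_I=(w_i)_{i\in I}$.

\subsection{Free tuples and the Schanuel property}

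A point is \emph{algebraic} if its coordinates lie in $\Omega$. Two points $x,x'$ are \emph{conjugate} if $x'=F^ax$ for some $a\in\bbZ$.

\begin{definition}
A tuple $(x_1,\ldots,x_k)$ of points of $K^m$ is \emph{$g$-separated} if $x_j\neq F^ax_i$ whenever $i\neq j$ and $0\leq a\leq g$. It is \emph{$g$-free} if, in addition, no $x_i$ is algebraic. It is \emph{free} if it is $g$-free for all $g$. We apply these words to tuples in $Y_N$ by looking at base points.
\end{definition}

A map $\varphi:\Omega^m\to\Omega^N$ is \emph{equivariant} if it commutes with $F$. A \emph{$\varphi$-tuple} is a tuple of points of its graph.

By an ultrapower we mean the ultrapower $K$ of $\Omega$ for a non-principal ultrafilter on $\bbN$. A sequence of points over $\Omega$ has a limit over $K$, which lies in a given constructible set if and only if almost all terms do. A sequence of equivariant maps $\varphi_\nu$ has a limit $\varphi_\infty:K^m\to K^N$, which commutes with $F$.

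\begin{definition}
The sequence $(\varphi_\nu)$ has the \emph{Schanuel property} if, in every ultrapower, every free $\varphi_\infty$-tuple $w$ of length $k$ satisfies $\td(w)\geq kN$. A single map has this property if the constant sequence does.
\end{definition}

\subsection{Uniform varieties}
Let $V$ be an irreducible locally closed subvariety of an affine space. For a set $\Sigma$ of coordinates, let $V_\Sigma$ be the closure of the corresponding projection of $V$. We call $V$ \emph{uniform} if, for all $\Sigma\subset\Sigma'$, the fiber of $V_{\Sigma'}\to V_\Sigma$ over every point in the image of $V$ has dimension $\dim V_{\Sigma'}-\dim V_\Sigma$. Every sufficiently small dense open subset of an irreducible variety is uniform. Thus every constructible set is a finite union of uniform varieties.

For $V\subset Y_N^k$, we identify $I\subset[k]$ with the set of all coordinates of $w_I$, and put
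\[ \delta_V(I)=\dim V_I-N|I|. \]

\subsection{Critical sets and tight families}

\begin{definition}
Let $k\geq1$.
\begin{enumerate}
\item A constructible set $U\subset Y_N^k$ is \emph{critical} if, for every $I\subsetneq[k]$, all fibers of $U\to Y_N^I$ have dimension less than $(k-|I|)N$.
\item A locally closed set $\calW\subset\bbA^b\times Y_N^k$ is a \emph{tight family} if, for every $I\subsetneq[k]$, all fibers of $\calW\to\bbA^b\times Y_N^I$ have dimension at most $(k-|I|)N$.
\end{enumerate}
In both cases $I=\emptyset$ is included.
\end{definition}

\begin{lemma}\label{lem.minimal}
Let $\beta\in K^b$, and let $w\in Y_N(K)^k$ satisfy $\td(w/\beta)<kN$. Then $w$ has a non-empty subtuple $w'$ such that $(\beta,w')$ lies in a tight family. If $b=0$, we can arrange that $w'$ lies in a uniform critical set $V$ for which $\delta_V$ is negative on the full index set and non-negative on its proper subsets.
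\end{lemma}
\begin{proof}
Replace $w$ by a minimal subtuple satisfying the inequality. For $I\subsetneq[k]$ we then have $\td(w_I/\beta)\geq N|I|$, so $\td(w/\beta,w_I)<(k-|I|)N$. Take a uniform dense open subset of the locus of $(\beta,w)$.
\end{proof}

\section{Random equivariant maps}\label{sect.random}

To give an equivariant map is to give, at each closed point of $\bbA^m_{\bbF_q}$, a vector with entries in the residue field. In this section we choose these vectors uniformly and independently, and determine which varieties contain $\varphi$-tuples. We use B\'ezout's inequality freely, together with the fact that an affine variety of dimension $\rho$ and degree $D$ has at most $Dq^{e\rho}$ points with coordinates in $\bbF_{q^e}$.

\subsection{Varieties that are avoided}

\begin{proposition}\label{prop.schanuel}
Almost every $\varphi$ has the Schanuel property.
\end{proposition}
\begin{proof}
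Let $V\subset Y_N^k$ be uniform, with $\delta_V([k])<0$ and $\delta_V(I)\geq0$ for $I\subsetneq[k]$. Choose $D$ such that, on any $\rho$-dimensional fiber of any $V_{\Sigma'}\to V_\Sigma$, any $\rho+1$ coordinates satisfy a non-zero polynomial equation of degree at most $D$. Choose $g$ with $q^g>D$. We will show that, almost surely, $V$ contains only finitely many $g$-separated $\varphi$-tuples. Then $V$ contains no free $\varphi_\infty$-tuple, and the proposition follows from Lemma \ref{lem.minimal} and countability.

The \emph{type} of a $\varphi$-tuple consists of the partition $[k]=C_1\sqcup\cdots\sqcup C_s$ by conjugacy of base points, the degree $e_j$ of the base points in $C_j$, and the residues $a_i\in\bbZ/e_j$ such that $w_i=F^{a_i}\omega_j$, where $\omega_j$ is the first entry in $C_j$. There are $O(e^{2k})$ types with $\max e_j=e$. Fix a $g$-separated type, and order the classes so that the numbers $\lambda_j=e_j/|C_j|$ are non-decreasing.

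We count the points of $V$ that could be $\varphi$-tuples of this type, by choosing the coordinates of $\omega_1,\ldots,\omega_s$ one at a time. Suppose the next one is a coordinate $z\in\bbF_{q^{e_j}}$ of $\omega_j$. The vector $(z^{q^{a_i}})_{i\in C_j}$ must lie in a fiber of some $V_{\Sigma'}\to V_\Sigma$, whose dimension $\rho$ does not depend on the earlier choices. We claim that there are at most $Dq^{\rho\lambda_j}$ possibilities for $z$.

This is clear if $\rho=|C_j|$ or $\rho=0$. Otherwise, the $a_i$ cut the cycle $\bbZ/e_j$ into $|C_j|$ arcs, each longer than $g$. By averaging, some $\rho$ consecutive arcs have total length at most $\rho\lambda_j$. A fixed conjugate $z'$ of $z$ therefore satisfies
\[ H\big(z',z'^{\,q^{b_1}},\ldots,z'^{\,q^{b_\rho}}\big)=0, \]
where $H\neq0$ has degree at most $D$, the terms of $0<b_1<\cdots<b_\rho$ differ by more than $g$, and $b_\rho\leq\rho\lambda_j$. Since $q^g>D$, distinct monomials of $H$ give distinct powers of $z'$. This proves the claim.

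Each candidate is a $\varphi$-tuple with probability $q^{-N\sum e_j}$. Put $\delta_j=\delta_V(C_1\cup\cdots\cup C_j)$ and $\delta_0=0$. The expected number of $\varphi$-tuples of this type in $V$ is then $O(q^\eta)$, where
\[ \eta=\sum_{j=1}^s\lambda_j(\delta_j-\delta_{j-1})=\lambda_s\delta_s-\sum_{j<s}(\lambda_{j+1}-\lambda_j)\delta_j\leq-\lambda_s\leq-e/k. \]
As $\sum_e e^{2k}q^{-e/k}$ converges, we conclude.
\end{proof}

\subsection{Varieties that are met}

We call an irreducible closed subvariety $W\subset Y_N^k$ \emph{unobstructed} if its generic point is free and $\delta_W(I)\geq0$ for all $I$. For $\mathbf b\in\bbZ^k$, we write $F^{\mathbf b}w=(F^{b_i}w_i)_i$.

\begin{lemma}\label{lem.product}
Let $W\subset Y_N^k$ be closed and irreducible. If $F^{\mathbf b}W=W$ for some non-constant $\mathbf b\in\bbZ^k$, then $W=W_I\times W_{[k]\setminus I}$ for some $\emptyset\neq I\subsetneq[k]$.
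\end{lemma}
\begin{proof}
Since $W$ is stable under a power of $F$, we may multiply $\mathbf b$ by a positive integer and add a constant vector so that $\min b_i=0$. Let $I=\{i:b_i=0\}$, and let $I'$ be its complement. Let $w$ be the generic point of $W$, and let $L=\Omega(w)$.

Suppose that $H$ vanishes on $W$. Modulo the ideal of $W_I$, write $H=\sum A_l(w_I)B_l(w_{I'})$ with the $A_l(w_I)\in L$ linearly independent over $\Omega$. Since $\bigcap_tL^{q^t}=\Omega$, they are linearly independent over $L^{q^t}$ for large $t$. Now $H(F^{t\mathbf b}w)=0$, and $(F^{t\mathbf b}w)_{I'}$ is a generic point of $W_{I'}$ with coordinates in $L^{q^t}$. Hence every $B_l$ vanishes on $W_{I'}$, and $H$ vanishes on $W_I\times W_{I'}$.
\end{proof}

\begin{proposition}\label{prop.dense}
For almost every $\varphi$, the $\varphi$-tuples are Zariski dense in every unobstructed variety.
\end{proposition}
\begin{proof}
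We use induction on $k$. By countability, it suffices to show that an arbitrarily small uniform dense open subset $V$ of an unobstructed $W$ almost surely contains a $\varphi$-tuple. Write $\delta=\delta_W$.

\emph{Case 1: $\delta(I)=0$ for some $\emptyset\neq I\subsetneq[k]$.} Take $I$ maximal, and let $w$ be the generic point of $W$. By induction, $\varphi$-tuples are dense in $W_I$.

Suppose that some base point $x_j$ with $j\notin I$ is algebraic over $\Omega(w_I)$. Then $\delta(I\cup\{j\})=0$, so $I\cup\{j\}=[k]$. Thus $\dim W=kN$ and $W=W'\times\bbA^N$, where $W'$ is the locus of $(w_I,x_j)$. In an ultrapower, choose a $\varphi_\infty$-tuple that is a generic point of $W_I$, lift it to $W'$, and append $\varphi_\infty(x_j)$. The result is a free $\varphi_\infty$-tuple in $W$. By Proposition \ref{prop.schanuel} it is a generic point of $W$, so it lies in $V$. Hence $V$ contains a $\varphi$-tuple.

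Suppose instead that no such $x_j$ exists. Shrink $V$ so that its points are $g$-separated, where $q^g>\deg W$. Choose a $\varphi$-tuple in the image of $V$ in $W_I$, and let $\Phi$ be a component of the fiber of $V$ above it. By uniformity, $\dim\Phi_\Sigma\geq\dim W_{I\cup\Sigma}-\dim W_I$ for every $\Sigma$. Hence $\delta_\Phi\geq0$, and no base point $x_j$ with $j\notin I$ is constant on $\Phi$. An identity $x_j=F^ax_i$ on $\Phi$ would then make some plane projection of $\Phi$ a curve of degree $q^a$. This forces $q^a\leq\deg W$, which we have excluded. So the closure of $\Phi$ is unobstructed, and we conclude by induction.

\emph{Case 2: $\delta(I)\geq1$ for all $\emptyset\neq I\subsetneq[k]$.} Put $\epsilon=\delta([k])$. Let $V$ be defined over $\bbF_{q^{e_0}}$, and let $e$ range over large multiples of $e_0$. Let $V_e$ be the set of points of $V(\bbF_{q^e})$ whose base points have degree $e$ and are pairwise non-conjugate. Every other point of $V(\bbF_{q^e})$ satisfies an equation $x_j=F^ax_i$, with $0\leq a\leq e/2$, that does not hold identically on $W$. By Lang--Weil \cite{lang-weil}, we get $\#V_e\sim q^{e\dim W}$. The number $T_e$ of $\varphi$-tuples in $V_e$ therefore satisfies $\bbE[T_e]\sim q^{e\epsilon}$.

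To bound $\bbE[T_e^2]$, sort pairs $(w,w')$ of $\varphi$-tuples by the set $I$ of indices $i$ such that $w'_i$ is conjugate to an entry of $w$. Given $w$, there are $O(e^{|I|})$ candidates for $w'_I$, and then $O(q^{e(\dim W-\dim W_I)})$ for $w'$. Each pair occurs with probability $q^{-eN(2k-|I|)}$. So $I$ contributes $O(e^{|I|}q^{e(2\epsilon-\delta(I))})$. This is $O(q^{2e\epsilon})$ unless $I=[k]$ and $\epsilon=0$.

In that case we claim that the contribution is $O(e)$. Cutting $\bbZ/e$ at the largest gap between the exponents, we find that $w'$ is a permutation of $F^aF^{\mathbf b}w$, with
\[ 0\leq a<e,\qquad\min b_i=0,\qquad\max b_i\leq e-e/k. \]
Fix $a$ and the permutation. Then $F^{\mathbf b}w$ must lie in a variety $W''$ obtained from $W$ by conjugating and permuting the factors. If $F^{\mathbf b}W\neq W''$, this imposes on $w$ a non-trivial equation of degree $O(q^{e-e/k})$, so $\mathbf b$ contributes $O(q^{-e/k})$. At most one $\mathbf b$ satisfies $F^{\mathbf b}W=W''$: otherwise Lemma \ref{lem.product} would give $0=\epsilon=\delta(I')+\delta([k]\setminus I')\geq2$ for some $I'$. That one $\mathbf b$ contributes $O(1)$. Summing over $\mathbf b$, $a$ and the permutation proves the claim.

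By Cauchy--Schwarz, the probability that $T_e>0$ is at least a positive constant times $1/e$. These events are independent, since $T_e$ depends only on the values at points of degree $e$. By Borel--Cantelli, one of them occurs almost surely.
\end{proof}

\section{Rigid polynomials}\label{sect.rigid}

In this section we construct polynomials over $\bbF_q$ whose graphs meet the members of a tight family with bounded multiplicity. It will matter later that all constants depend only on the family.

\subsection{Statement}

Let $\calW\subset\bbA^b\times Y_R^k$ be a tight family, and let $H_1,\ldots,H_t$ generate the ideal of its closure. Let $x\in(K^m)^k$, and let $\gamma_i$ be a vector of $R$ power series in variables $u_i$ centered at $x_i$. If $(\beta,x,\gamma(x))\in\calW$, let $\fraka\subset K[[u-x]]$ be the ideal generated by the $H_l(\beta,u,\gamma(u))$, and put
\[ \mult(\beta,\gamma)=\dim_KK[[u-x]]/\fraka. \]
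Let $\frakm$ be the maximal ideal. By Nakayama's lemma, $\mult(\beta,\gamma)\leq\ell$ if and only if $\fraka+\frakm^{\ell+1}$ has colength at most $\ell$, and in that case $\frakm^\ell\subset\fraka$. This is an open condition on $\beta$, $x$ and the $\ell$-jet of $\gamma$.

A \emph{piecewise rational map} on $\bbA^m$ consists of a finite partition into locally closed pieces and, for each piece, a vector of rational functions on $\bbA^m$ that are regular along it. We require all of this to be defined over $\bbF_q$. Such a map has a value and a germ at every point of $K^m$.

\begin{definition}
A piecewise rational map $\Psi:\bbA^m\to\bbA^R$ is \emph{$(\ell,g)$-rigid} for $\calW$ if its germs have multiplicity at most $\ell$ whenever $x\in(K^m)^k$ is $g$-free and $(\beta,x,\Psi(x))\in\calW(K)$, for any $K$.
\end{definition}

\begin{lemma}\label{lem.no-solution}
If $\Psi$ is $(\ell,g)$-rigid for $\calW$, $\beta$ is algebraic, and $x$ is $g$-free, then $(\beta,x,\Psi(x))\notin\calW$.
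\end{lemma}
\begin{proof}
Otherwise the generators of $\fraka$ are rational functions over $\Omega$ that vanish at $x$. They then vanish on the locus of $x$, which has positive dimension, so the multiplicity is infinite.
\end{proof}

\begin{theorem}\label{thm.rigid}
Fix $R=R_1+R_2$. To each tight family $\calW\subset\bbA^b\times Y_R^k$ one can attach positive integers $\ell(\calW)$ and $g(\calW)$ with the following property. Given finitely many tight families, there is a polynomial map $f:\bbA^m\to\bbA^{R_1}$ over $\bbF_q$ such that, for every piecewise rational $\rho:\bbA^m\to\bbA^{R_2}$, there is a polynomial map $h$ over $\bbF_q$ for which $(f,\rho+h)$ is $(\ell(\calW),g(\calW))$-rigid for each of the given $\calW$.
\end{theorem}

The proof occupies the rest of this section. We show that large multiplicity has large codimension in the space of jets, and then that sets of large codimension can be avoided over $\bbF_q$.

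\subsection{Jets of large multiplicity}
Let $\calJ_\ell^R$ be the affine space of Taylor coefficients of order at most $\ell$ of $R$ functions of $m$ variables. For a tight family $\calW$, let
\[ E_\ell\subset(\bbA^m)^k\times(\calJ_\ell^R)^k \]
be the constructible set of $(x,\gamma)$ such that, for some $\beta$, we have $(\beta,x,\gamma(x))\in\calW$ and $\mult(\beta,\gamma)>\ell$. The next lemma is a form of the infinite codimension argument of singularity theory (cf. \cite{tougeron}).

\begin{lemma}\label{lem.codim}
As $\ell\to\infty$, we have $\dim E_\ell-k\dim\calJ_\ell^R\to-\infty$.
\end{lemma}
\begin{proof}
We first show that every $\ell$-jet above a point $(\beta,w)\in\calW(\Omega)$ extends to a germ of finite multiplicity. Represent the jet by polynomials $\gamma_i$. Let $\Lambda$ be the space of tuples $\eta=(\eta_i)$, where $\eta_i$ is a vector of forms of degree $\ell+1$ in $u_i-x_i$. Consider
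\[ \{(\eta,u)\;:\;(\beta,u,(\gamma+\eta)(u))\in\calW\}, \]
and stratify it by the set $I=\{i:u_i=x_i\}$. The stratum for $I$ maps to the fiber of $\calW$ over $(\beta,w_I)$, and the non-empty fibers of this map have dimension $\dim\Lambda-(k-|I|)R$. By tightness, every stratum has dimension at most $\dim\Lambda$. For general $\eta$ there are thus only finitely many $u$, and $\mult(\beta,\gamma+\eta)$ is finite.

Now let $T_\ell$ be the closed set of jets of multiplicity greater than $\ell$ in the trivial bundle of $\ell$-jets over $\calW$. For $\ell'>\ell$, the set $T_{\ell'}$ lies in the pre-image of $T_\ell$. The pre-image of each component of $T_\ell$ is irreducible and, by the first paragraph, is not contained in $T_{\ell'}$ when $\ell'$ is large. Hence $\dim T_\ell-k\dim\calJ^R_\ell\to-\infty$. Finally, $E_\ell$ is the image of $T_\ell$.
\end{proof}

\subsection{Avoiding sets of large codimension}

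\begin{lemma}\label{lem.values}
Let $x_1,\ldots,x_s\in K^m$ be non-algebraic, and let $H\in K[y_1,\ldots,y_s]$ be non-zero. Suppose that $q^a>\deg_{y_i}H$ whenever $x_j=F^ax_i$ with $j\neq i$ and $a\geq0$. Then $H(G(x_1),\ldots,G(x_s))\neq0$ for some polynomial $G$ over $\bbF_q$.
\end{lemma}
\begin{proof}
Suppose that $H$ vanishes on the additive group $\Gamma$ of all vectors $(G(x_i))_i$, and take such an $H$ of least total degree. For $v\in\Gamma$, the polynomial $H(y+v)-H(y)$ has smaller degree, satisfies the same bounds, and vanishes on $\Gamma$, so it is zero. The coefficient of each non-constant monomial in $y$ in $H(y+z)-H(y)$ is therefore a polynomial in $z$ that vanishes on $\Gamma$, and it is zero for the same reason. Thus $H$ is additive: $H=\sum c_{il}\,y_i^{p^l}$.

By linear independence of characters, two of the ring homomorphisms $G\mapsto G(x_i)^{p^l}$ with $c_{il}\neq0$ coincide, say those for $(i,l)$ and $(j,l')$ with $l\geq l'$. Constants show that $p^{l-l'}=q^a$ for an integer $a$, and then $x_j=F^ax_i$ with $q^a\leq\deg_{y_i}H$. If $i=j$, then $a>0$ and $x_i$ is algebraic. If $i\neq j$, we contradict the hypothesis.
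\end{proof}

\begin{lemma}\label{lem.cutting}
Let $E\subset\bbA^b\times(\calJ_\ell^R)^k$ be constructible, with all fibers over $\bbA^b$ of codimension at least $k^2m$. There is an integer $g(E)$ with the following property. Given finitely many such sets $E$ with the same $R$, each with a piecewise regular map $\pi_E:(\bbA^m)^k\to\bbA^b$, there is a polynomial map $f:\bbA^m\to\bbA^R$ over $\bbF_q$ such that
\[ \big(\pi_E(x),j^\ell f(x_1),\ldots,j^\ell f(x_k)\big)\notin E \]
for each $E$ and each $g(E)$-free tuple $x$.
\end{lemma}
\begin{proof}
List the Taylor coefficients by decreasing order of differentiation, breaking ties in a fixed way. We reveal them one at a time, at all $k$ points at once, so that each step reveals a vector in $\bbA^k$. After each step, consider the codimension of the fiber of $E$ in the space of unrevealed coefficients, which is infinite if the fiber is empty. Call the step a \emph{drop} if this codimension decreases.

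A step lowers the codimension by at most $k$, and for a point of $E$ the codimension ends at $0$. A point of $E$ therefore has at least $km$ drops. Given the parameter and the earlier steps, the vectors that cause a drop are not dense in $\bbA^k$. They form a constructible family, so they lie in a hypersurface whose degree is bounded by a constant $D(E)$. Choose $g(E)$ with $q^{g(E)}>D(E)$.

Let $\ell_0$ be the largest order that occurs, and let $P>\ell_0$ be a power of $q$. We take each component of $f$ in the form
\[ \sum_{|\alpha|\leq\ell_0}u^\alpha G_\alpha(u)^P. \]
Its Taylor coefficient of index $\alpha$ is $G_\alpha^P$ plus terms that involve only $G_{\alpha'}$ with $|\alpha'|>|\alpha|$. So we can choose the $G_\alpha$ in the order of our list, and each choice reveals one coefficient. For every $E$ and $j$, we will maintain the following property:
\begin{quote}
a $g(E)$-free tuple $x$ with at least $j$ drops so far has $\td(x)\leq km-j$.
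\end{quote}
Since $\td(x)\geq1$ for such tuples, this will prove the lemma.

Suppose the property holds before some step. The tuples with at least $j$ drops form a constructible set, and being $g(E)$-free is preserved by generization. So a $g(E)$-free scheme-theoretic point of this set with $\td(x)=km-j$ is the generic point of one of finitely many irreducible pieces. It suffices to choose the next polynomial $G$ so that no drop occurs at these finitely many points, for all $E$ and $j$.

At each such point, after translating and taking $P$th roots of coefficients, it is enough that $(G(x_i))_i$ lie outside a certain hypersurface of degree at most $D(E)$. Embed the residue fields of these points in one field $K$ so that they are algebraically independent over $\Omega$. Entries of different tuples are then non-conjugate. We obtain $G$ by applying Lemma \ref{lem.values} to the concatenated tuple and the product of the equations.
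\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.rigid}]
Put $\kappa=k^2m$. By Lemma \ref{lem.codim}, choose $\ell=\ell(\calW)$ so that the fibers of $E_\ell$ over $(\bbA^m)^k$ have codimension at least $2\kappa$. Split a tuple of jets as $(\gamma',\gamma'')$ according to $R=R_1+R_2$. Let $E'$ be the set of $(x,\gamma')$ over which the fiber of $E_\ell$ has codimension less than $\kappa$. Its fibers over $x$ have codimension at least $\kappa$. Let
\[ E''=\{(x,\gamma',\xi;\gamma'')\;:\;(x,\gamma')\notin E',\ (x,\gamma',\xi+\gamma'')\in E_\ell\}. \]
Its fibers over $(x,\gamma',\xi)$ also have codimension at least $\kappa$. Put $g(\calW)=\max(g(E'),g(E''))$.

Apply Lemma \ref{lem.cutting} to the sets $E'$, with $\pi(x)=x$, to obtain $f$. Given $\rho$, apply it to the sets $E''$, with $\pi(x)=(x,j^\ell f(x),j^\ell\rho(x))$, to obtain $h$. The jets of $(f,\rho+h)$ at a $g(\calW)$-free tuple then lie outside $E_\ell$.
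\end{proof}

\section{Approximation by forms}\label{sect.approximation}

In this section we imitate a map with the Schanuel property by homogeneous polynomials. Let $X\subset\bbA^m$ be the closed subvariety of non-zero vectors whose first non-zero coordinate is $1$. The map $X\to\bbP^n$ is a piecewise isomorphism.

\subsection{Statement}

\begin{theorem}\label{thm.approximation}
To each critical set $U\subset(X\times\bbA^N)^k$ one can attach an integer $g(U)$ with the following property. Let $\varphi$ have the Schanuel property, let $B\subset X(\Omega)$ be finite, and let finitely many critical sets be given. Then, for arbitrarily large $d$, there is a $G\in S_d^N$ such that
\begin{enumerate}
\item $G=\varphi$ on $B$, and
\item for each given $U$, every $g(U)$-separated $G$-tuple in $U$ is a $\varphi$-tuple.
\end{enumerate}
\end{theorem}

We will use Theorem \ref{thm.rigid} with $R_1=N$ and $R=2^mN$, and \emph{rigid} will mean $(\ell(\calW),g(\calW))$-rigid. A tight family $\calW\subset\bbA^b\times Y_N^k$ gives a tight family $\calW\times\bbA^{k(R-N)}$ in $\bbA^b\times Y_R^k$, and we assign to $\calW$ the constants of the latter. A map $(f,\rho+h)$ is rigid for the product exactly when $f$ is rigid for $\calW$.

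\subsection{Changing finitely many values}
For a polynomial map $f:\bbA^m\to\bbA^N$ over $\bbF_q$, let $\theta_e$ be the map that equals $\varphi$ on $\bbF_{q^e}^m$ and $f$ elsewhere. We must control tuples that use both kinds of values.

\begin{proposition}\label{prop.splice}
For each critical $U$, there are a finite set $\calL_1(U)$ of tight families and an integer $g_1(U)$ with the following property. Suppose that $f$ is rigid for the members of $\calL_1(U)$ and that $\varphi$ has the Schanuel property. If $e=s!$ with $s$ large, then every $g_1(U)$-separated $\theta_e$-tuple in $U$ has all its base points in $\bbF_{q^e}^m$.
\end{proposition}
\begin{proof}
Write $U$ as a finite union of uniform varieties $V$. Consider all triples $(V,\Sigma,I_1)$, where $\emptyset\neq I_1\subset[k]$ and $\Sigma$ is a set of coordinates disjoint from $I_1$, such that
\begin{equation}\label{eq.tight}
\dim V_{\Sigma\cup I_1}-N|I_1|\leq\dim V_{\Sigma\cup I'}-N|I'|\quad\text{for all }I'\subset I_1.
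\end{equation}
By uniformity and semicontinuity of fiber dimension, the image of $V$ lies in an open subset of $V_{\Sigma\cup I_1}$ that is a tight family with parameters $\Sigma$. Let $\calL_1(U)$ consist of one such family for each triple. Let $\ell\geq1$ bound their constants $\ell(\calW)$, and let $D$ be such that the ideals of all the $V_\Sigma$ are generated in degree at most $D$. Choose $g=g_1(U)$ at least as large as each $g(\calW)$, with $q^g>\ell D$.

Suppose that the conclusion fails for infinitely many $s$. In an ultrapower we obtain a $g$-separated point $w$ of some $V$, and a partition $[k]=I_0\sqcup A\sqcup I$ with $I\neq\emptyset$, such that:
\begin{itemize}
\item $w_{I_0}$ is algebraic;
\item $w_A$ is a $\varphi_\infty$-tuple with no algebraic base point;
\item $w_I$ is an $f$-tuple with no algebraic base point.
\end{itemize}

\emph{Choice of coordinates.} In each conjugacy class of entries of $w_A$, choose the representative from which the others are obtained by applying $F$. By the Schanuel property, any $j$ of the representatives have transcendence degree at least $jN$. Recall Rado's theorem \cite{rado}: finitely many subsets of a matroid have an independent transversal if any $j$ of them have a union of rank at least $j$. Using each representative $N$ times, we can thus select $N$ coordinates from each so that all the selected values are algebraically independent. Call this set of values $\mathbf y$.

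Select the same coordinates in the conjugate entries. We obtain $M=N|A|$ coordinates $z_1,\ldots,z_M$, whose values at $w$ have the form $y^{q^a}$ with $y\in\mathbf y$ and $a\geq0$. Order them so that $a$ is non-increasing. Two exponents $a$ that belong to the same $y$ differ by more than $g$.

Put $\Sigma_j=I_0\cup\{z_1,\ldots,z_j\}$ and
\[ d_j=\min_{I'\subset I}\big(\dim V_{\Sigma_j\cup I'}-\dim V_{I_0}-N|I'|\big). \]
The $d_j$ are non-decreasing, and $d_0\leq0$. Taking $I'=I$ and using that $U$ is critical, we get $d_M<M$. A non-empty set $I_1$ attaining the minimum $d_j$ satisfies \eqref{eq.tight} with $\Sigma=\Sigma_j$. If $d_0<0$, such a set exists for $j=0$, which contradicts Lemma \ref{lem.no-solution}. So $d_0=0$, and $d_{j-1}=d_j$ for some $j$.

Let $I_1$ attain the minimum $d_j$. Then it also attains $d_{j-1}$, and
\begin{equation}\label{eq.finite}
\dim V_{\Sigma_j\cup I_1}=\dim V_{\Sigma_{j-1}\cup I_1}.
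\end{equation}
Let $\beta$ be the vector of coordinates of $w$ in $\Sigma_{j-1}$, and let $z=z_j(w)=y^{q^a}$.

\emph{A deformation.} Let $K'$ be an algebraic closure of $K((t))$, with valuation $\ord$. The order of a vector is the least order of an entry. Complete $\mathbf y$ to a transcendence basis of $\Omega(w)$. The substitution $y\mapsto y+t$, fixing the rest of the basis, extends to an $\Omega$-embedding $\Omega(w)\to K'$ that moves each element by a quantity of positive order. Indeed, use Hensel's lemma for the separable part of the extension, and unique $p$th roots for the rest. Denote images by primes. Then $w'\in V$, the tuple $w'_I$ is an $f$-tuple, and our ordering gives
\[ \ord(z'-z)=q^a,\qquad\ord(\beta'-\beta)\geq q^{a+g}. \]

Suppose that $I_1\neq\emptyset$, and let $H_l$ be the equations of the family for $(V,\Sigma_{j-1},I_1)$. Since $H_l(\beta',w'_{I_1})=0$, we have $\ord H_l(\beta,w'_{I_1})\geq q^{a+g}$. Rigidity gives $\frakm^\ell\subset\fraka$, and this inclusion holds already in the local ring at $x_{I_1}$. Evaluating at $x'_{I_1}$, we find that $\ord(x'_{I_1}-x_{I_1})\geq q^{a+g}/\ell$. As $f$ is a polynomial, the vector $v=(\beta,w_{I_1})$ satisfies
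\[ \ord(v'-v)\geq q^{a+g}/\ell. \]
This also holds if $I_1=\emptyset$.

By \eqref{eq.finite} and uniformity, the fiber of $V_{\Sigma_j\cup I_1}$ over $v$ is finite. So some equation $H$ of $V_{\Sigma_j\cup I_1}$, of degree at most $D$, restricts to a non-zero polynomial $H(v,\cdot)$ over $K$. Since $H(v',z')=0$, we obtain
\[ Dq^a\geq\ord H(v,z')\geq\ord(v'-v)\geq q^{a+g}/\ell. \]
This contradicts the choice of $g$.
\end{proof}

\subsection{A formula involving Frobenius}\label{subsec.formula}
Fix $e$. We now write down forms that agree with $\theta_e$ on $X(\bbF_Q)$, for $Q$ a large power of $q^e$. Let $u_0,\ldots,u_n$ be the coordinates on $\bbA^m$. The polynomial
\[ \Lambda_Q(t)=\frac{t^Q-t}{t^{q^e}-t} \]
equals $1$ on $\bbF_{q^e}$ and $0$ on the rest of $\bbF_Q$. For $T\subset\{0,\ldots,n\}$, put $\Delta_T(u)=\prod_{i\in T}(u_i^Q-u_i)$ and
\[ \chi_T(u)=\begin{cases}\prod_{i\in T}(u_i^{q^e}-u_i)^{-1}&\text{if }T=\{i:u_i\notin\bbF_{q^e}\},\\0&\text{otherwise.}\end{cases} \]
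Then $\prod_i\Lambda_Q(u_i)=\sum_T\Delta_T(u)\chi_T(u)$ at every point $u$.

Choose a polynomial map $f_1$ over $\bbF_q$ that equals $\varphi-f$ on $\bbF_{q^e}^m$. For $T\neq\emptyset$, let $h_T:\bbA^m\to\bbA^N$ be a polynomial map over $\bbF_q$, to be chosen later. Define a piecewise rational map $\Psi=(\psi_T)_T:\bbA^m\to\bbA^R$ by
\[ \psi_\emptyset=f+f_1\chi_\emptyset=\theta_e,\qquad\psi_T=h_T+f_1\chi_T\quad(T\neq\emptyset). \]
The map $\Psi$ does not depend on $Q$, and
\[ \Theta_Q:=\sum_T\Delta_T\psi_T=f+f_1\prod_i\Lambda_Q(u_i)+\sum_{T\neq\emptyset}\Delta_Th_T \]
is a polynomial map of degree at most $mQ+O(1)$. We homogenize it by putting
\begin{equation}\label{eq.form}
G_Q(x)=\sum_{j=0}^n\big(x_j^{Q-1}\big)^{2m}\prod_{i<j}\big(1-(x_i/x_j)^{Q-1}\big)\,\Theta_Q(x/x_j),
\end{equation}
where $x_0,\ldots,x_n$ are the coordinates of $x$. For large $Q$, the $j$th term is a polynomial divisible by $x_j$, and $G_Q\in S_d^N$ with $d=2m(Q-1)$.

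Let $x\in X$ have its first non-zero coordinate in position $j_0$. The terms with $j<j_0$ vanish at $x$, and the term $j_0$ is $\Theta_Q(x)$. A term with $j>j_0$ vanishes if $x_j\in\bbF_Q$: either $x_j=0$, or the factor with $i=j_0$ is zero. Hence
\begin{equation}\label{eq.agree}
G_Q=\theta_e\quad\text{on }X(\bbF_Q).
\end{equation}

\subsection{Points that are not fixed by Frobenius}
Formula \eqref{eq.form} makes sense in a more abstract setting. Let $\sigma$ be an automorphism of $K$ fixing $\Omega$, and let $\Psi:K^m\to K^R$ be any map commuting with $\sigma$ and $F$. For $x\in X(K)$, define $G_\sigma(x)$ by \eqref{eq.form}, with the following changes: omit the terms with $x_j=0$, use $\sum\Delta_T\psi_T$ for $\Theta_Q$, and read $t^Q$ as $\sigma t$ and $t^{Q-1}$ as $\sigma t/t$, or as $0$ if $t=0$. Then $G_\sigma$ commutes with $\sigma$ and $F$.

Call the points $x/x_j$ the \emph{lifts} of $x$. The value $G_\sigma(x)$ is a linear function of the values of $\Psi$ at the distinct lifts, with coefficients in $\bbF_q(x,\sigma x)$. This linear function is surjective, because $\psi_\emptyset(x)$ has coefficient $1$: as above, a term with $j>j_0$ and $x_j=1$ vanishes.

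\begin{proposition}\label{prop.chain}
For each critical $U\subset(X\times\bbA^N)^k$, there are a finite set $\calL_2(U)$ of tight families and an integer $g_2(U)$ with the following property. Let $(K,\sigma,\Psi)$ be as above, and suppose that $U$ contains a $g_2(U)$-separated $G_\sigma$-tuple whose base points are not all algebraic. Then $(\beta,u,\Psi(u))\in\calW$ for some $\calW\in\calL_2(U)$, some algebraic $\beta$, and some $g(\calW)$-free tuple $u$.
\end{proposition}
\begin{proof}
It suffices to treat each possibility for the set $I_0\subsetneq[k]$ of indices with algebraic base point. We first prove a statement without bounds.

\emph{Claim.} Let $w\in U$ be a $G_\sigma$-tuple such that $\beta=w_{I_0}$ is fixed by $\sigma$ and the remaining base points $x_i$ form a free tuple. Then there is a free tuple $u$ of lifts of the points $\sigma^tx_i$, with $t\geq0$ and $i\notin I_0$, such that $(\beta,u,\Psi(u))$ lies in some tight family.

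For a finite set $A$ of conjugacy classes of non-algebraic points of $X(K)$, put
\[ \delta(A)=\td\big((x,G_\sigma(x))_{x\in A}\,/\,\beta\big)-N|A|. \]
This does not depend on the choice of representatives. It is invariant under $\sigma$, and it is submodular. As $U$ is critical, $\delta$ is negative on the set of classes of the $x_i$ with $i\notin I_0$. Let $A$ be a minimal subset on which it is negative, and put $A_t=A\cup\sigma A\cup\cdots\cup\sigma^tA$. If $\sigma^{t+1}A\not\subset A_t$, then minimality gives
\[ \delta(A_{t+1})\leq\delta(A_t)+\delta(\sigma^{t+1}A)-\delta(\sigma^{t+1}A\cap A_t)\leq\delta(A_t)-1. \]
Thus $\delta(A_t)<0$ for all $t$, and either some $A_t$ is stable under $\sigma$ or $\delta(A_t)\to-\infty$. Since $|\sigma A_t\setminus A_t|\leq|A|$, in both cases some $C=A_t$ satisfies $\delta(C)+n|\sigma C\setminus C|<0$. Consequently,
\[ \td\big((x,\sigma x,G_\sigma(x))_{x\in C}\,/\,\beta\big)<N|C|. \]

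Represent the classes in $C$ by points $\sigma^tx_i$, and let $u_1,\ldots,u_s$ be the distinct lifts of these representatives. They form a free tuple, since a relation $u_j=F^au_i$ gives the same relation in $\bbP^n$. The $sR$ coordinates of $\Psi(u)$ satisfy $N|C|$ independent inhomogeneous linear equations over the field generated by the $x$, $\sigma x$ and $G_\sigma(x)$. This field contains $u$. Hence $\td(u,\Psi(u)/\beta)<sR$, and the claim follows from Lemma \ref{lem.minimal}.

We now apply compactness. Use the language of fields with symbols for the elements of $\Omega$, for $\sigma$ and $\Psi$, and for $w$. The hypotheses of the claim are a set of first-order axioms, in which freeness is expressed by infinitely many inequations. The claim says that every model satisfies one of the sentences
\[ \text{``$u$ is $g(\calW)$-separated and $(\beta,u,\Psi(u))\in\calW$,''} \]
where $\calW$ is a tight family and $u$ is a specified tuple of lifts of points $\sigma^tx_i$ with $i\notin I_0$. By compactness, a finite disjunction of these sentences follows from finitely many of the axioms. Let $\calL_2(U)$ consist of the families that occur, and let $g_2(U)$ bound the exponents $a$ in the inequations $x_j\neq F^ax_i$ that are used.

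A tuple as in the proposition satisfies these finitely many axioms. Indeed, $w_{I_0}$ is algebraic because $G_\sigma$ commutes with $F$, so it is fixed by $\sigma$. The entries of the resulting $u$ are lifts of non-algebraic points, so $u$ is $g(\calW)$-free.
\end{proof}

\subsection{Proof of the approximation theorem}

\begin{proof}[Proof of Theorem \ref{thm.approximation}]
Put $g(U)=\max(g_1(U),g_2(U))$. We choose $f$, $e$, $h$ and $Q$, in that order.

Apply Theorem \ref{thm.rigid} to all the families in $\calL_1(U)$ and $\calL_2(U)$, for the given $U$, to obtain $f$. In particular, $f$ is rigid for the members of each $\calL_1(U)$. Choose $e$ as in Proposition \ref{prop.splice} for all the given $U$, and so that $B\subset\bbF_{q^e}^m$. With the notation of section \ref{subsec.formula}, let $h=(h_T)$ be given by Theorem \ref{thm.rigid} for $\rho=(f_1\chi_T)_{T\neq\emptyset}$. At non-algebraic points, $\Psi$ has the same germs as $(f,\rho+h)$. So $\Psi$ is rigid for the members of each $\calL_2(U)$.

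Let $Q=q^{s!}$. We claim that, for large $s$, every $g(U)$-separated $G_Q$-tuple in $U$ has its base points in $X(\bbF_Q)$. If not, take a limit of counterexamples in an ultrapower $K$. The limit $\sigma$ of the maps $t\mapsto t^Q$ is an automorphism fixing $\Omega$, and the limit of $G_Q$ on $X$ is $G_\sigma$. The limit of the base points is not fixed by $\sigma$, so it is not algebraic. Proposition \ref{prop.chain} now contradicts Lemma \ref{lem.no-solution}.

Take $G=G_Q$ with $s$ large. By the claim and \eqref{eq.agree}, a $g(U)$-separated $G$-tuple in $U$ is a $\theta_e$-tuple. By the choice of $e$, it is a $\varphi$-tuple. Finally, $G=\theta_e=\varphi$ on $B$.
\end{proof}

\begin{corollary}\label{cor.sequence}
Let $\varphi$ have the Schanuel property. There are $G_\nu\in S_{d_\nu}^N$, with $d_\nu\to\infty$, such that
\begin{enumerate}
\item for each $x\in X(\Omega)$, we have $G_\nu(x)=\varphi(x)$ for large $\nu$, and
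\item in every ultrapower, every free $G_\infty$-tuple $w\in(X\times\bbA^N)^k$ has $\td(w)\geq kN$.
\end{enumerate}
\end{corollary}
\begin{proof}
Enumerate the points of $X(\Omega)$ and the critical sets, and obtain $G_\nu$ by applying Theorem \ref{thm.approximation} to the first $\nu$ of each. If (2) fails, then by Lemma \ref{lem.minimal} some critical set $U$ contains a free $G_\infty$-tuple. Almost all of its terms are $g(U)$-separated $G_\nu$-tuples in $U$, so it is a $\varphi_\infty$-tuple. This contradicts the Schanuel property of $\varphi$.
\end{proof}

\section{Proofs of the main theorems}\label{sect.proofs}

In this section we pass from values to jets, and combine the results of sections \ref{sect.random} and \ref{sect.approximation}. We identify $\bbP^n$ with $X$, which affects neither constructible sets nor dimensions.

\subsection{The local-global principle}

\begin{proof}[Proof of Theorem \ref{thm.local-global}]
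Let $P>r$ be a power of $q$, and put $N=c\binom{n+P}{n}$. Write an element of $S_d^N$ as $G=(G_\alpha)$, with $G_\alpha\in S_d^c$ indexed by the monomials $x^\alpha$ of degree $P$, and put
\[ f_G=\sum_\alpha x^\alpha G_\alpha^P\in S_{P(d+1)}^c. \]
Here powers are taken coordinatewise. A $P$th power is constant to order $r$. For $x\in X(\Omega)$ we therefore have $j^rf_G(x)=\lambda_x(G(x))$, where
\[ \lambda_x(y)=\sum_\alpha y_\alpha^P\cdot j^r(x^\alpha)(x). \]
The map $\lambda_x$ is the $P$th power map followed by a surjective linear map defined over $\bbF_q(x)$. So, if $\varphi$ is a random equivariant map, then $x\mapsto\lambda_x(\varphi(x))$ is the random family of jets that defines $\mu(\calZ)$. For $Z\in\calZ$, let $Z'\subset(X\times\bbA^N)^k$ be its pre-image under $\lambda$, which is constructible.

Since $\mu(\calZ)>0$, there is a $\varphi$ that satisfies the conclusions of Propositions \ref{prop.schanuel} and \ref{prop.dense} and for which no $Z'$ contains a $\varphi$-tuple. Let $(G_\nu)$ be given by Corollary \ref{cor.sequence}. We show that $f_{G_\nu}$ avoids $\calZ$ for large $\nu$.

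If not, then in some ultrapower a set $Z'$ contains a $G_\infty$-tuple $w$. The entries of $w$ with algebraic base point lie on the graph of $\varphi$, so there must be other entries. We can write these as $w_i=F^{a_i}\omega_{\tau(i)}$, where $a_i\geq0$ and $\omega$ is a free $G_\infty$-tuple. By Corollary \ref{cor.sequence}, applied to all subtuples, the locus $W$ of $\omega$ is unobstructed.

Keeping the algebraic entries fixed, the same formulas define a morphism $W\to Y_N^k$. It sends the generic point into $Z'$, and hence it sends a dense open subset into $Z'$. That subset contains a $\varphi$-tuple by Proposition \ref{prop.dense}. Since $\varphi$ is equivariant, its image is a $\varphi$-tuple in $Z'$. This is a contradiction.
\end{proof}

\subsection{The dimension count}

\begin{proof}[Proof of Theorem \ref{thm.count}]
Let $\calZ_e$ be obtained from $\calZ$ by discarding the tuples that satisfy (1) or (2). In the overdetermined case, discard only those that satisfy (1). Then $\calZ_e$ is a condition.

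A random family of jets is the restriction to $X$ of a random equivariant map $\varphi$ with $N=N_0$. We claim that if $\varphi$ has the Schanuel property, then it avoids $\calZ_e$ for large $e$. Otherwise, in an ultrapower, some $Z\in\calZ$ contains a $\varphi_\infty$-tuple $w$ with no algebraic base point. In the first case $w$ is free, and $\td(w)\leq\dim Z<kN_0$. In the overdetermined case, write $w_i=F^{a_i}\omega_{\tau(i)}$ with $\omega$ a free $\varphi_\infty$-tuple of length $s$. Definition \ref{def.overdetermined} gives $\td(\omega)<sN_0$. Either inequality contradicts the Schanuel property.

By Proposition \ref{prop.schanuel}, it follows that $\mu(\calZ_e)\to1$. Whether a family of jets avoids $\calZ_e$ is independent of its jets at the points of degree at most $e$. So, for large $e$, the probability remains positive when we add to $\calZ_e$ the finite subset of $J$ that excludes all but the prescribed jets at those points. We conclude by Theorem \ref{thm.local-global}.
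\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.bertini}]
In Theorem \ref{thm.count}, prescribe jets with non-zero constant terms. No bad tuple can then contain a point of degree at most $e$.
\end{proof}

\section{Applications}\label{sect.applications}

We give two examples of how Definition \ref{def.overdetermined} is checked in practice. In both, the case $s=k$ is the classical count, since Frobenius preserves dimension. In particular, a subset of $J$ is overdetermined as soon as it has codimension greater than $n$. This applies to the jets at which the zero scheme of $f$ fails to be transverse to a given smooth subvariety.

\subsection{Multisecant lines}

\begin{theorem}
Let $2\leq c\leq n-1$, and let finitely many smooth locally closed subvarieties of $\bbP^n_{\bbF_q}$ be given. For infinitely many $d$, there is a smooth complete intersection over $\bbF_q$ of $c$ hypersurfaces of degree $d$ that is transverse to the given subvarieties and meets every line of $\bbP^n_\Omega$ in at most $(2n-2)/(c-1)$ points.
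\end{theorem}

For example, over every finite field there are smooth complete intersection curves in $\bbP^3$, of arbitrarily large degree, with no five geometric points on a line.

\begin{proof}
Let $k$ be the least integer with $k(c-1)>2n-2$. Let $Z$ consist of the jets with zero constant terms at $k$ distinct collinear points. By Corollary \ref{cor.bertini}, it suffices to show that $Z$ is overdetermined. Fix $\tau$ and the $a_i$, and let $x_1,\ldots,x_s\in\bbP^n(K)$ be such that the points $F^{a_i}x_{\tau(i)}$ are distinct and lie on a line $L$. We must show that $\td(x)<sc$.

If $L$ is algebraic, then $\td(x)\leq s<sc$. Assume from now on that it is not.

Suppose that some fiber of $\tau$ has at least three elements. Then $L$ contains distinct points $v$, $F^av$ and $F^bv$, with $0<a<b$ and $v$ conjugate to some $x_j$. Every vector $\tilde v$ above $v$ satisfies an equation $F^b\tilde v=\alpha\tilde v+\alpha'F^a\tilde v$. For given $(\alpha,\alpha')$ this equation has finitely many solutions. The vectors in question therefore form a cone of dimension at most $2$, and $\td(v)\leq1$. As $v$ determines $L$, we again get $\td(x)\leq s$.

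Otherwise, $\tau$ has $s_1$ fibers of size one and $s_2$ of size two, with $k=s_1+2s_2$. If $s_2=0$, then $\td(x)\leq2n-2+k<kc$. If $s_2>0$, then $L$ is determined by a single $x_j$, so $\td(L)\leq n$. Moreover, a point $v$ with $v,F^av\in L$ and $a\neq0$ is the intersection of the distinct lines $L$ and $F^{-a}L$. Hence $\td(x)\leq n+s_1$. We conclude because
\[ sc-s_1=s_1(c-1)+s_2c\geq\tfrac12k(c-1)+s_2>n.\qedhere \]
\end{proof}

\subsection{Multitangent lines}

We return to the question with which we began. Write $i_x(C,L)$ for the intersection multiplicity of a plane curve $C$ and a line $L$ at $x$.

\begin{theorem}
For infinitely many $d$, there is a smooth plane curve $C$ of degree $d$ over $\bbF_q$ such that every line $L\subset\bbP^2_\Omega$ satisfies
\[ \sum_{x\in C\cap L}\big(i_x(C,L)-1\big)\leq2. \]
\end{theorem}
\begin{proof}
Take $n=2$, $c=1$ and $r=3$. For integers $m_1,\ldots,m_k\geq2$ with $\sum(m_i-1)=3$, let $Z$ consist of the jets of curves that are smooth at $k$ distinct points of a line $L$ and meet $L$ there with multiplicities at least $m_i$. By Corollary \ref{cor.bertini}, applied to these sets and to the set of singular jets, it suffices to show that each $Z$ is overdetermined.

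The line and the points depend on $k+2$ parameters, and the contact imposes $k+3$ linear conditions on the jets. So $Z$ has codimension at least $2k+1$, which settles the case $s=k$.

If $s<k$, then two of the jets are related by $F^a$, for a fixed $a\neq0$. Both have tangent line $L$, so $F^aL=L$. This leaves finitely many lines. Each of the $s$ jets must be based at a point of one of these lines and be tangent to it, which has codimension $3$ in $J$. The total codimension is thus at least $3s>2s$.
\end{proof}

\end{document}
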